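# Logarithmic Approximation and Certificates for Interacting Fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time $O(\log n)$-approximation for the largest eigenvalue, equivalently the ground energy, of an arbitrary traceless quartic Hamiltonian in $n$ Majorana operators. The best previous ratio was $O(\sqrt n)$ [Par26]. Our ratio matches the Charikar–Wirth guarantee for Boolean quadratic programming, which is a special case, and a ratio below some fixed power of $\log n$ is quasi-NP-hard. The algorithm is classical. It outputs a certified upper bound and a description of an efficiently preparable state. Its analysis shows that the degree-6 sum-of-squares relaxation has integrality gap $O(\log n)$. For Hamiltonians of any fixed degree $2d$, we approximate the operator norm within $\widetilde O(n^{d/2-1})$. This is a factor $\widetilde\Omega(\sqrt n)$ better than Gaussian states can guarantee.

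Our starting point is the reweighting method of Hsieh, Kothari, Pesenti and Trevisan for cubic optimization, which turns the variance of a quadratic form into a mean. For fermions, only part of the variance can be converted. We show that the rest is described by a tensor with bounded flattenings, and that every such tensor can be realized, up to a logarithmic factor, by a short unitary evolution.

## 1 Introduction

This paper concerns *fermionic optimization*: approximate the largest eigenvalue $\lambda_{\max}(H)$ of a traceless Hermitian polynomial $H$ in anticommuting operators $\gamma_1,\dots,\gamma_n$. Replacing $H$ by $-H$ gives the ground energy problem. The quartic case describes two-body interactions. It includes electronic structure, the Hubbard model and the Sachdev–Ye–Kitaev (SYK) model, and solving it to inverse-polynomial precision is QMA-hard [LCV07].

The commuting analog is well understood. The substitution $x_j=\mathrm i\gamma_{2j-1}\gamma_{2j}$ turns a Boolean quadratic form into a quartic Hamiltonian. For such forms, SDP rounding gives an $O(\log n)$-approximation [CW04], and approximation within $\log^c n$ is quasi-NP-hard for some $c>0$ [ABH+05]. Bravyi, Gosset, König and Temme [BGKT19] extended the $O(\log n)$ ratio to two-local qubit Hamiltonians.

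For fermions, they obtained only $O(n\log n)$. They asked whether Gaussian states always achieve a constant fraction of the optimum, which would have given $O(\log n)$. The answer is no: Gaussian states lose a factor $\Omega(\sqrt n)$ on the SYK model [HO22]. Hastings and O'Donnell nevertheless approximated SYK instances within a constant, using a quantum algorithm. They raised the possibility that degree four, unlike higher degrees, admits good approximations. Since then, constant ratios have been found for sparse Hamiltonians [HSHT23, HPT23] and for classes with classical interactions [STH25, DFS26]. For general quartic Hamiltonians, Parekh [Par26] recently reached $O(\sqrt n)$. It has remained open whether any polylogarithmic ratio is possible.

### 1.1 Our results

Our first result shows that quartic fermionic optimization admits the same ratio as its Boolean special case.

**Theorem 1.1** (Informal, see Theorem 3.1). *There is a polynomial-time classical $O(\log n)$-approximation for $\lambda_{\max}(H)$, for every quartic Hamiltonian $H$. The degree-6 sum-of-squares relaxation has integrality gap $O(\log n)$.*

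By [ABH+05], the ratio is optimal up to the power of the logarithm, unless NP has quasi-polynomial-time algorithms. Degree six is necessary, since the degree-4 relaxation has gap $\Omega(\sqrt n)$ on SYK instances [HO22]. Quadratic terms can be included in $H$: the reduction of [BGKT19, Lemma 6] removes them using one extra mode and preserves $\lambda_{\max}$.

**The output state.** The algorithm describes a state that a polynomial-size quantum circuit prepares, and it reports the energy of that state up to a factor $1\pm O(1/\log n)$. The energies in [Par26] are classically computable to inverse-polynomial accuracy. If that accuracy is required, we obtain ratio $O(n^\varepsilon)$ for every fixed $\varepsilon>0$ (Remark 3.4).

**Higher degree.** Our second result covers all even degrees.

**Theorem 1.2** (Informal, see Theorem 4.1). *For every fixed $d\ge3$, the operator norm of a homogeneous Hamiltonian of degree $2d$ can be certifiably approximated within $O(n^{d/2-1}\log^{d-1}n)$ in polynomial time.*

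For odd $d$, complex conjugation of coefficients sends $H$ to $-H$, so the norm equals $\lambda_{\max}(H)$. Boolean polynomials of degree $d$ are a special case. Up to logarithmic factors, we match the ratio $O(n^{d/2-1})$ that [HKPT24] obtain for them. In contrast, Gaussian states lose $\Omega(n^{d/2-1/2})$ on the degree-$2d$ SYK model [HSHT23]. We know of no earlier published worst-case guarantee for dense Hamiltonians of degree six or more. We do not claim that this ratio is optimal.

### 1.2 Technical overview

**Turning variance into mean.** To round a cubic form $\sum_jx_jq_j$, [HKPT24] use Cauchy–Schwarz to pass to the second moments of the quadratics $q_j$. They then reweight the solution, following [BKS17], until a quadratic has mean comparable to its standard deviation. At that point a quadratic rounding applies.

We begin in the same way, with $H=\sum_j\gamma_jQ_j$ and $Q_j$ cubic. By anticommutation, the square of a cubic is controlled by the second moments of quadratics. This is the $T_2$ condition of quantum chemistry [Erd78], and it underlies the SYK certificate of [HO22]. The obstacle is that quadratics fluctuate in every fermionic state, so their variance cannot all become a mean.

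We therefore extract only the variance above a constant threshold. For quartic $H$, a trace-penalized least-squares problem does this. The extracted part is rounded to a Gaussian state as in [So09, BGKT19]. The optimality conditions show that *every flattening* of the residual tensor has bounded operator norm.

The closest earlier result is in [Par26]. There, the fourth moments of a true state are approximated by those of a Gaussian mixture, with error $O(1)$ in the $n^2\times n^2$ operator norm and $O(\sqrt n)$ in Frobenius norm. A Frobenius bound does not make the residual realizable by a state. Our bound on the $n\times n^3$ flattening does.

**Realizing the residual.** Given a tensor $y$ with bounded flattenings, we start from maximally entangled pairs of Majoranas. We evolve one half under the Hamiltonian with coefficients $y$. This is a variant of the SYK state of [HO22], whose analysis uses the randomness of the coefficients. Our analysis is deterministic. Flattening bounds survive the contractions that occur in commutators, so we can control the Taylor series of the evolution to order $\log n$.

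**Higher degree.** Here we reweight the state itself, by weakly measuring the quadratics of large variance. This parallels the use of conditioning to reduce covariance in [BRS11]. A bound on the variance of quadratics then propagates to all degrees and saves a factor $\sqrt n$.

### 1.3 Organization of the paper

Section 2 collects notation and basic tools. Section 3 treats quartic Hamiltonians. Section 4 treats higher degrees.

## 2 Preliminaries

Throughout, $n\ge4$ is even, and implicit constants depend only on the degree. SDPs are solved to inverse-polynomial relative accuracy, which our bounds absorb.

### 2.1 Majorana polynomials

The operators $\gamma_j$ are Hermitian and satisfy $\gamma_j\gamma_l+\gamma_l\gamma_j=2\delta_{jl}$. We write $\tau$ for the normalized trace and $\|x\|_2=\tau(x^*x)^{1/2}$.

Tensors are real, with Frobenius norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$. The orthogonal projection onto antisymmetric tensors is $\mathrm{Alt}$. For $I\in[n]^r$, let $e_I$ be the corresponding basis tensor, and let $Y_I$ be the slice of $Y$ with first $r$ indices fixed to $I$. Put $Y\circ_rY'=\sum_{I\in[n]^r}Y_I\otimes Y'_I$.

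For $Y$ of order $k$, define the Hermitian operator
$$\gamma(Y)=\mathrm i^{\binom k2}\sum_{j_1,\dots,j_k}(\mathrm{Alt}\,Y)_{j_1\dots j_k}\,\gamma_{j_1}\cdots\gamma_{j_k}.$$
We use the same notation for other Majorana families. The input is $H=\gamma(T)$ with $T\ne0$ antisymmetric.

For antisymmetric $Y,Y'$ of orders $k,k'$, we have $\|\gamma(Y)\|_2^2=k!\|Y\|^2$ and
$$\gamma(Y)\gamma(Y')=\sum_{r\ge0}\zeta_r\binom kr\binom{k'}r r!\;\gamma(Y\circ_rY'),\tag{1}$$
where $\zeta_r\in\{\pm1,\pm\mathrm i\}$ depends only on $k,k',r$. Reversing the product multiplies the $r$-th term by $(-1)^{kk'-r}$. In particular, for a vector $u$ and antisymmetric $b,c$ of orders 2 and 3,
$$\gamma(b)^2=2\|b\|^2+\gamma(b\otimes b),\qquad \gamma(c)^2=6\|c\|^2+9\sum_j\gamma(c_j\otimes c_j),\qquad \gamma(u\otimes c)=-\tfrac{\mathrm i}2[\gamma(u),\gamma(c)].\tag{2}$$

### 2.2 Sum-of-squares SDPs

A *degree-6 pseudo-state* is a linear functional $\widetilde{\mathbb E}$ on polynomials of degree at most 6 that respects adjoints, has $\widetilde{\mathbb E}1=1$, and satisfies $\widetilde{\mathbb E}[p^*p]\ge0$ whenever $\deg p\le3$. Every state is a pseudo-state. Let $\mathrm{SOS}(H)$ be the maximum of $\widetilde{\mathbb E}H$ over pseudo-states.

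The $k$-th *moment tensor* of a state or pseudo-state is the antisymmetric tensor $\Gamma_k$ with $\langle\Gamma_k,Y\rangle=\widetilde{\mathbb E}\gamma(Y)$. Every state has $\|\Gamma_2\|_{\rm op}\le1$. Conversely, each antisymmetric $A$ with $\|A\|_{\rm op}\le1$ is the second moment tensor of a Gaussian state. That state has $\Gamma_4=3\,\mathrm{Alt}(A\otimes A)$ [Bra05].

### 2.3 Flattenings

A subset $S$ of the index positions of $Y$ defines a matrix $Y_{S|S^c}$, called a *flattening*. For $Y$ of even order, let
$$\|Y\|_{\rm all}=\max_{S,S^c\ne\emptyset}\|Y_{S|S^c}\|_{\rm op},\qquad \|Y\|_{\rm odd}=\max_{|S|\text{ odd}}\|Y_{S|S^c}\|_{\rm op}.$$
Both norms are at most $\|Y\|$, and SDPs can optimize over their unit balls. Both are invariant under permuting positions, so $\mathrm{Alt}$ does not increase them. Moving one position between $S$ and $S^c$ changes the operator norm by a factor of at most $\sqrt n$.

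The next lemma is in the spirit of standard bounds on matrix networks [MS12].

**Lemma 2.1** (Contraction). *Let $Y,Y'$ have even order. Let $Z$ be their contraction along $r\ge1$ pairs of positions, and suppose each factor keeps a free position. Then $\|Z\|_{\rm all}\le\|Y\|_{\rm all}\|Y'\|_{\rm all}$. If $r$ is odd, then also $\|Z\|_{\rm odd}\le\|Y\|_{\rm odd}\|Y'\|_{\rm odd}$.*

*Proof.* Let $F,F'$ be the free positions of $Y,Y'$, and let $R$ be the contracted positions. The matrix $Z_{S|S^c}$ is a product of two flattenings, each tensored with an identity. Hence
$$\|Z_{S|S^c}\|_{\rm op}\le\|Y_{S\cap F\,|\,(F\setminus S)\cup R}\|_{\rm op}\;\|Y'_{(S\cap F')\cup R\,|\,F'\setminus S}\|_{\rm op}.$$
The same holds with the factors exchanged.

If $S,S^c\neq\emptyset$, then after a possible exchange $S\cap F$ and $F'\setminus S$ are nonempty. This proves the first claim. If $|S|$ and $r$ are odd, exchange so that $|S\cap F|$ is odd. Then $|(S\cap F')\cup R|$ is odd too, which proves the second. ∎

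### 2.4 Gaussian rounding

The following is the usual rounding for orthogonality constraints [CW04, So09].

**Lemma 2.2.** *Let $(A,y)$ be a centered jointly Gaussian pair of antisymmetric tensors, of orders $2$ and $q-2$. Suppose $\mathbb E[MM^{\mathsf T}]\preceq3I$ whenever $M$ is $A$ or an odd flattening of $y$. Suppose also that $g:=\mathbb E\langle T,A\otimes y\rangle\ge2\|T\|$. Then for some $R=O(\sqrt{\log n})$, with probability $n^{-O(1)}$,*
$$\|A\|_{\rm op}\le R,\qquad \|y\|_{\rm odd}\le R,\qquad\langle T,A\otimes y\rangle\ge g/4.$$

*Proof.* A centered Gaussian $N_1\times N_2$ matrix with $\mathbb EMM^{\mathsf T}\preceq3I$ and $\mathbb EM^{\mathsf T}M\preceq3I$ satisfies $\Pr[\|M\|_{\rm op}>R]\le(N_1+N_2)e^{-R^2/6}$ [Tro12]. The transpose of an odd flattening is an odd flattening. So for suitable $R$, the event $\mathcal E$ that both norm bounds hold has probability at least $1-n^{-8}$.

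Let $\xi=\langle T,A\otimes y\rangle$. Both $\mathbb E\|A\|^2$ and $\mathbb E\|y\|^2$ are at most $3n$, so $\mathbb E\xi^2\le27n^2\|T\|^2$. By Cauchy–Schwarz, $\mathbb E[\xi1_{\mathcal E}]\ge g-\|T\|\ge g/2$. On $\mathcal E$ we have $\xi\le nR^2\|T\|\le nR^2g$. Thus $\xi1_{\mathcal E}\ge g/4$ with probability at least $1/(4nR^2)$. ∎

## 3 Rounding SoS relaxations for quartic Hamiltonians

In this section $T$ has order four.

**Theorem 3.1.** *A deterministic polynomial-time algorithm computes a number $\mathrm{UB}$ with*
$$\lambda_{\max}(H)\le\mathrm{SOS}(H)\le\mathrm{UB}\le O(\log n)\cdot\lambda_{\max}(H).$$
*Furthermore, a randomized polynomial-time classical algorithm outputs, with high probability, a description of a state $\omega$ with $\omega(H)\ge\mathrm{UB}/O(\log n)$. It also outputs $\omega(H)$ up to a factor $1\pm O(1/\log n)$. A polynomial-size quantum circuit prepares $\omega$ to inverse-polynomial accuracy.*

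We view tensors of order four as operators on $n\times n$ matrices. Let $\mathcal P$ be the cone of tensors $X=\sum_lA_l\otimes A_l$ with antisymmetric matrices $A_l$. These are the positive semidefinite operators supported on antisymmetric matrices. The partial trace of such an $X$ is $\mathrm{tr}_2X=\sum_lA_lA_l^{\mathsf T}$.

### 3.1 Splitting a pseudo-state

**Lemma 3.2.** *The fourth moment tensor $\Gamma$ of any degree-6 pseudo-state can be written as*
$$\Gamma=3\,\mathrm{Alt}\,X+\kappa,\qquad X\in\mathcal P,\quad\mathrm{tr}_2X\preceq3I,\quad\|\kappa\|_{\rm all}\le10.$$
*Moreover, $\widetilde{\mathbb E}\gamma(b)^2\le11\|b\|^2+\langle b,Xb\rangle$ for every antisymmetric matrix $b$.*

*Proof.* Let $X=\sum_lA_l\otimes A_l$ minimize
$$\tfrac16\|\Gamma-3\,\mathrm{Alt}\,X\|^2+3\,\mathrm{tr}\,X$$
over $\mathcal P$, and put $\kappa=\Gamma-3\,\mathrm{Alt}\,X$. The gradient at $X$ is $3I-\kappa$. The optimality conditions are therefore
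$$\kappa\preceq3I,\qquad\kappa A_l=3A_l\quad\text{for all }l.\tag{3}$$

Let $t=\|\mathrm{tr}_2X\|_{\rm op}$ and $X^\times=3\,\mathrm{Alt}\,X-X$. For antisymmetric $b$ we have $X^\times b=-2\sum_lA_lbA_l^{\mathsf T}$. By Cauchy–Schwarz, $\|X^\times\|_{\rm op}\le2t$. Since $\Gamma=\kappa+X^\times+X$,
$$\langle b,\Gamma b\rangle\le(3+2t)\|b\|^2+\sum_l\langle A_l,b\rangle^2.\tag{4}$$

Fix a unit vector $u$. Put
$$c=\sum_ju_j\kappa_j,\qquad s=\|c\|^2,\qquad t_u=\sum_l\|A_l^{\mathsf T}u\|^2.$$
By (3), $\langle c_j,A_l\rangle=3(A_l^{\mathsf T}u)_j$. Since $c$ is antisymmetric, the three pairings in $3\,\mathrm{Alt}(A_l\otimes A_l)$ have the same inner product with $u\otimes c$. Hence
$$\langle\Gamma,u\otimes c\rangle=s+3\sum_{l,j}(A_l^{\mathsf T}u)_j\langle c_j,A_l\rangle=s+9t_u.$$
By (2) and Cauchy–Schwarz for pseudo-states, the square of this quantity is at most $\widetilde{\mathbb E}\gamma(c)^2=6s+9\sum_j\langle c_j,\Gamma c_j\rangle$. Applying (4) to each $c_j$ gives
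$$(s+9t_u)^2\le(33+18t)s+81t_u.\tag{5}$$

First choose $u$ with $t_u=t$. The terms $18ts$ cancel, leaving
$$81\,t(t-1)\le33s-s^2\le33^2/4.$$
Thus $t\le3$. For arbitrary $u$, (5) now gives $(s+9t_u)^2\le87(s+9t_u)$, so $s\le87$. The $n\times n^3$ flattenings of $\kappa$ therefore have norm less than 10.

It remains to bound the $n^2\times n^2$ flattening. By (3), $\kappa$ acts as $3I$ on the range of $X$, and it preserves the orthogonal complement. For antisymmetric $b$ in that complement, $\widetilde{\mathbb E}\gamma(b)^2\ge0$ gives
$$\langle b,\kappa b\rangle=\langle b,\Gamma b\rangle-\langle b,X^\times b\rangle\ge-8\|b\|^2.$$
Hence $-8I\preceq\kappa\preceq3I$. The last claim follows from (2) and (4). ∎

### 3.2 Realizing tensors with bounded flattenings

We describe the construction for any even order $k\ge4$, since Section 4 needs it too.

Add Majoranas $\sigma_1,\dots,\sigma_n$ that anticommute with the $\gamma_j$. Let $\omega_0$ be the state in which $\mathrm i\sigma_j\gamma_j=1$ for all $j$. For an antisymmetric tensor $y$ of order $k$, set
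$$\Phi_\theta(x)=e^{\mathrm i\theta\gamma(y)}\,x\,e^{-\mathrm i\theta\gamma(y)},\qquad\omega_\theta=\omega_0\circ\Phi_\theta.$$
Define real tensors of order $k$ by
$$Z^{(j)}_{IJ}(\theta)=\tau\big(\gamma(e_I)\,\Phi_\theta(\gamma(e_J))\big),\qquad I\in[n]^j,\ J\in[n]^{k-j}.$$

The map $\Phi_\theta$ fixes each $\sigma_j$. For $I\in[n]^j$ and any polynomial $x$ in $\gamma$, the value $\omega_0(\sigma(e_I)x)$ equals $\tau(\gamma(e_I)x)$ up to a phase that depends only on $j$. Consequently, for $\chi=a_1\sigma+a_2\gamma$ and antisymmetric $T'$ of order $k$,
$$\omega_\theta(\chi(T'))=\sum_{j=1}^{k-1}\pm\binom kj a_1^ja_2^{k-j}\,\langle T',Z^{(j)}(\theta)\rangle,\tag{6}$$
with signs that depend only on $k$ and $j$. The terms $j=0$ and $j=k$ vanish because both marginals of $\omega_\theta$ are maximally mixed.

If $a_1^2+a_2^2=1$, then $\chi_1,\dots,\chi_n$ are Majoranas, and $\omega_\theta$ restricts to a state on them. To prepare it, prepare $\omega_0$, simulate $\gamma(y)$ for time $\theta$, apply a Gaussian rotation, and discard half of the modes.

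**Lemma 3.3.** *Let $\bullet\in\{\mathrm{odd},\mathrm{all}\}$ and $\|y\|_\bullet\le1$. There is $c_k>0$ such that the following hold for $|\theta|\le c_k(\log n)^{1-k/2}$.*

1. *$\|Z^{(1)}(\theta)-\mu_k\theta y\|_\bullet=O(\theta^2)$, where $\mu_k=\pm2\cdot k!$ depends only on $k$.*
2. *If $k=4$ and $\bullet=\mathrm{all}$, then $\|\mathrm{Alt}\,Z^{(2)}(\theta)\|_{\rm all}=O(\theta^2)$.*

*Proof.* Let $D=\mathrm i[\gamma(y),\cdot\,]$, so that $\Phi_\theta=e^{\theta D}$. Write
$$\frac{D^m\gamma_a}{m!}=\sum_{\ell\text{ odd}}\gamma(Y^{m,\ell}_a),$$
where $Y^{m,\ell}$ has order $\ell+1$, has first index $a$, and is antisymmetric in the other indices. Only $\ell\le1+m(k-2)$ occur. Put
$$w_m=\sum_\ell\sqrt{\ell!}\;\|Y^{m,\ell}\|_\bullet.$$
Then $w_0=1$, and $\|D^m\gamma_a\|_2/m!\le w_m$ for every $a$.

*Growth of the coefficients.* By (1), $D$ contracts a term of degree $\ell$ with $y$ along an odd number $r\le k-1$ of positions. The new degree is $\ell'=\ell+k-2r$, and the coefficient is $\pm2\binom kr\ell!/(\ell-r)!$. Both tensors keep a free position, so Lemma 2.1 applies. Moreover,
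$$\frac{\ell!}{(\ell-r)!}\sqrt{\frac{\ell'!}{\ell!}}=\sqrt{\frac{\ell!}{(\ell-r)!}\cdot\frac{\ell'!}{(\ell-r)!}}\le(\ell+k)^{k/2}.$$
Hence $w_m\le O(m^{k/2-1})\,w_{m-1}$. So $w_m\le(Bm)^{m(k/2-1)}$ for some $B=B(k)$.

Let $N=\lceil2k\log_2n\rceil$. Choose $c_k$ so that $|\theta|(BN)^{k/2-1}\le1/2$. For $j\in\{0,1,2\}$ and $\max(j,1)\le m\le N$, we get
$$|\theta|^mw_m\le|\theta|^j(Bm)^{j(k/2-1)}2^{j-m}.$$
Therefore
$$\sum_{j\le m<N}(1+m)|\theta|^mw_m=O(|\theta|^j),\qquad|\theta|^Nw_N=O(\theta^2n^{-k}).\tag{7}$$

Let $x_a(\theta)=\sum_{m<N}\theta^mD^m\gamma_a/m!$. Each $\Phi_s$ is an isometry for $\|\cdot\|_2$, so Taylor's formula gives
$$\|\Phi_\theta(\gamma_a)-x_a(\theta)\|_2\le|\theta|^Nw_N=O(\theta^2n^{-k}).\tag{8}$$

*Part 1.* We have $Z^{(1)}_{aJ}(\theta)=\tau(\Phi_{-\theta}(\gamma_a)\gamma(e_J))$. By (8), up to an error $O(\theta^2)$ in Frobenius norm,
$$Z^{(1)}(\theta)=(k-1)!\sum_{m<N}(-\theta)^mY^{m,k-1}.$$
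The term $m=0$ vanishes, and $Y^{1,k-1}=\pm2ky$. By (7), the remaining terms have total $\bullet$-norm $O(\theta^2)$.

*Part 2.* We have $Z^{(2)}_{Iab}=\mathrm i\,\tau(\gamma(e_I)\Phi_\theta(\gamma_a)\Phi_\theta(\gamma_b))$. By (8) and Cauchy–Schwarz, replacing the evolved operators by $x_a$ and $x_b$ changes each entry by $O(\theta^2n^{-4})$. This is $O(\theta^2)$ in Frobenius norm.

Expand $x_ax_b$ over the two Taylor orders $m,m'$. The terms with $m+m'\le1$ sum to $\gamma_a\gamma_b+\theta D(\gamma_a\gamma_b)$. The first summand contributes only to entries with repeated indices, which $\mathrm{Alt}$ removes. The second has no quadratic part.

Now let $m+m'\ge2$. By (1), the quadratic part of the product comes from contracting $Y^{m,\ell}$ with $Y^{m',\ell'}$ along $r=(\ell+\ell'-2)/2$ positions, where $|\ell-\ell'|\le2$. There are two cases.

- If $r=0$, then $\ell=\ell'=1$. Since $k=4$, the map $D$ changes degrees by $\pm2$, so $Y^{m,1}=0$ for odd $m$. For even $m$, the matrix $Y^{m,1}$ is symmetric, because $D$ is antisymmetric for the trace inner product. So $\mathrm{Alt}$ removes these terms.
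- If $r\ge1$, Lemma 2.1 applies, since the positions $a$ and $b$ remain free. The coefficient in (1) is at most $\ell!\ell'!/r!\le(\ell+\ell')\sqrt{\ell!\ell'!}$.

In the second case $\ell+\ell'\le2(1+m)(1+m')$. By (7), the total all-norm is at most
$$O(1)\sum_{\substack{m,m'<N\\ m+m'\ge2}}(1+m)(1+m')|\theta|^{m+m'}w_mw_{m'}=O(\theta^2).\qquad∎$$

### 3.3 Proof of Theorem 3.1

The algorithm solves two SDPs:
$$G=\max\{3\langle T,X\rangle:X\in\mathcal P,\ \mathrm{tr}_2X\preceq3I\},$$
$$V=\max\{\langle T,y\rangle:y\text{ antisymmetric},\ \|y\|_{\rm all}\le1\}.$$
It sets $\mathrm{UB}=G+10V$. Lemma 3.2 gives $\mathrm{SOS}(H)\le\mathrm{UB}$. Taking $y=T/\|T\|$ shows $V\ge\|T\|$. It remains to find a state of energy $\mathrm{UB}/O(\log n)$.

**Case 1: $G\ge10V$.** Let $X=\sum_lA_l\otimes A_l$ be optimal. Sample $A=\sum_lg_lA_l$ with independent standard Gaussians $g_l$. Apply Lemma 2.2 with $y=A$ and $g=G/3\ge2\|T\|$.

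After polynomially many trials, with high probability we find $A$ with $\|A\|_{\rm op}\le R$ and $3\langle T,A\otimes A\rangle\ge G/4$. The Gaussian state with second moment tensor $A/R$ has energy at least $G/(4R^2)\ge\mathrm{UB}/O(\log n)$. Wick's formula gives this energy exactly.

**Case 2: $G<10V$.** Let $y$ attain $V$. Restrict $\omega_\theta$ to the Majoranas $\chi=\frac35\sigma+\frac45\gamma$, and call the resulting state $\omega$.

Every tensor $E$ satisfies $|\langle T,E\rangle|\le V\|\mathrm{Alt}\,E\|_{\rm all}$. Also $Z^{(3)}_{Ia}(\theta)=Z^{(1)}_{aI}(-\theta)$. So (6) and Lemma 3.3 give
$$\omega(H)=\mu\theta V+O(\theta^2V),\qquad\mu=\pm4\mu_4\cdot\tfrac{12}{25}\big(\tfrac{16}{25}\pm\tfrac9{25}\big).\tag{9}$$
The signs are absolute, and $\mu\ne0$ for every choice of them.

Take $|\theta|=c/\log n$ for a small constant $c$, with $\mu\theta>0$. Then
$$\omega(H)=(1\pm O(1/\log n))\,\mu\theta V\ge\mathrm{UB}/O(\log n).$$
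The algorithm outputs $(y,\theta)$ and the estimate $\mu\theta V$. ∎

**Remark 3.4** (More accurate energies). In Case 2, take $|\theta|=cn^{-\varepsilon}$ instead. By (9), the ratio becomes $O(n^\varepsilon)$. Truncating each $\Phi_{\pm\theta}(\gamma_a)$ at a fixed order $m$ determines every entry of $Z^{(1)},Z^{(2)},Z^{(3)}$ up to $O_m(|\theta|^m)$. So for every fixed $K$, the energy can be computed classically to relative error $n^{-K}$ in time $n^{O((K+1)/\varepsilon)}$.

## 4 Optimizing higher-degree Hamiltonians

In this section $T$ has fixed order $q=2d\ge6$.

**Theorem 4.1.** *Let $\Lambda=n^{d/2-1}\log^{d-1}n$. A deterministic polynomial-time algorithm computes a number $\mathrm{UB}$ with*
$$\|H\|_{\rm op}\le\mathrm{UB}\le O(\Lambda)\cdot\|H\|_{\rm op}.$$
*Furthermore, a randomized polynomial-time classical algorithm outputs descriptions of $O(1)$ efficiently preparable states. With high probability, one of them satisfies $|\omega(H)|\ge\mathrm{UB}/O(\Lambda)$.*

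A quantum computer can select the best of these states by estimating their energies.

The upper bound uses two quantities, in which $A$ and $y$ range over antisymmetric tensors:
$$V_1=\max_{\|y\|_{\rm odd}\le1}\langle T,y\rangle,\qquad V_2=\max_{\|A\|_{\rm op}\le1,\ \|y\|_{\rm odd}\le1}\langle T,A\otimes y\rangle.$$

### 4.1 Reweighting by a weak measurement

We first turn the large variances of quadratics into means. The cost is a constant factor in each moment. The measurement is the joint pointer measurement of Arthurs and Kelly [AK65].

**Lemma 4.2.** *For every state $\omega$ there is a random state $\omega_z$ such that:*

1. *$\mathbb E\,\omega_z(\gamma(Y))=2^{-k/2}\omega(\gamma(Y))$ for every tensor $Y$ of order $k$;*
2. *$\mathbb E\,\mathrm{Var}_{\omega_z}(\gamma(b))=O(\|b\|^2)$ for every antisymmetric matrix $b$.*

*Proof.* Let $X=\sum_lA_l\otimes A_l$ be given by Lemma 3.2 for $\omega$. Let $b_1,\dots,b_m$ be orthonormal eigenvectors spanning the eigenspaces of $X$ with eigenvalue at least 1. Let $\Pi$ project onto their span. Since $\Pi\preceq X$, we have $\sum_jb_jb_j^{\mathsf T}\preceq3I$.

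*Two noisy copies.* Extend $\omega$ by maximally mixed Majoranas $\eta_1,\dots,\eta_n$. Put $\gamma'=(\gamma+\eta)/\sqrt2$ and $\gamma''=(\gamma-\eta)/\sqrt2$. These are anticommuting Majorana families, and $\gamma'$ has the moments required in part 1. For antisymmetric $b,b'$,
$$\gamma'(b)-\gamma''(b')=\tfrac12\gamma(b-b')+\tfrac12\eta(b-b')+\mathrm i\sum_{j,l}(b+b')_{jl}\gamma_j\eta_l.$$
The last two terms have second moment $O(\|b\|^2+\|b'\|^2)$. So Lemma 3.2 gives
$$\omega\big((\gamma'(b)-\gamma''(b'))^2\big)\le O\big(\|b\|^2+\|b'\|^2+\langle b-b',X(b-b')\rangle\big).\tag{10}$$

*The measurement.* Add $m$ pointers with $[x_j,p_j]=\mathrm i$. Start them in the pure Gaussian state in which the $p_j$ are independent standard normals and the $x_j$ have mean zero and variance $1/4$. Put $P=\sum_jp_jb_j$. Apply $U=\exp(\mathrm i\gamma''(P)/8)$, and measure all the $x_j$.

Let $z$ be the outcome, and let $\omega_z$ be the conditional state of $\gamma'$. Both $U$ and the $x_j$ commute with $\gamma'$, so part 1 holds.

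Using $\mathrm i[\gamma''(P),\gamma''(b)]=-4\gamma''([P,b])$, we find
$$U^*x_jU=x_j-\tfrac18\gamma''(F_Pb_j),\qquad F_Pb=\int_0^1e^{sP/2}\,b\,e^{-sP/2}\,ds.$$
The map $F_P$ is a contraction. Let $\bar F=\mathbb EF_P$, which is symmetric because $P$ and $-P$ have the same law. The inequality $1-\cos x\le x^2/2$ gives
$$\langle b,(I-\bar F)b\rangle\le\tfrac1{24}\sum_j\|[b_j,b]\|^2\le\tfrac12\|b\|^2.$$
So for every $b$ there is $\beta=\sum_j\beta_jb_j$ with $\Pi\bar F\beta=\Pi b$ and $\|\beta\|\le2\|b\|$.

*The variance.* Estimate $\gamma'(b)$ by $-8\sum_j\beta_jz_j$. The average conditional variance is at most the mean squared error of this estimate. That error is the second moment, in the initial state, of
$$\gamma'(b)-\gamma''(F_P\beta)+8\sum_j\beta_jx_j.$$
By (10), it is at most $O(\|b\|^2)$ plus a constant times
$$\langle b-\bar F\beta,\,X(b-\bar F\beta)\rangle+\sum_l\mathrm{Var}_p\langle A_l,F_P\beta\rangle.$$

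The first term is $O(\|b\|^2)$, since $\Pi(b-\bar F\beta)=0$. For the second, differentiate the exponentials by Duhamel's formula. The gradient in $p$ of $\langle A_l,F_P\beta\rangle$ is an average of terms $\lambda\,\Pi[O^{\mathsf T}A_lO,\beta']$. Here $|\lambda|\le1$, the matrix $O$ is orthogonal, $\beta'$ is an orthogonal conjugate of $\beta$, and none of these depends on $l$. Since $\mathrm{tr}_2X\preceq3I$,
$$\sum_l\|[O^{\mathsf T}A_lO,\beta']\|^2\le12\|\beta\|^2.$$
The Gaussian Poincaré inequality now bounds the second term by $12\|\beta\|^2$. ∎

### 4.2 From quadratics to all degrees

Fix an antisymmetric $A$ with $\|A\|_{\rm op}\le1$, and put $C=I-\mathrm iA$. Let $W_A(Y)$ be $\gamma(Y)$ with each monomial replaced by its Wick-ordered version with respect to $C$. In anticommuting parameters $\xi$, Wick ordering is defined by ${:}e^{\xi\cdot\gamma}{:}=e^{\xi\cdot\gamma+\xi^{\mathsf T}C\xi/2}$. It satisfies
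$${:}e^{(\xi+\xi')\cdot\gamma}{:}=e^{\xi^{\mathsf T}C\xi'}\,{:}e^{\xi\cdot\gamma}{:}\;{:}e^{\xi'\cdot\gamma}{:}.$$
Comparing coefficients gives the usual formulas. For antisymmetric $Y,Y'$ of orders $k,k'$,
$$W_A(Y)=\gamma(Y)+\sum_{j\ge1}\alpha_{k,j}\,\gamma(A^{\otimes j}\circ_{2j}Y),\tag{11}$$
$$W_A(Y\otimes Y')=\sum_{r\ge0}\beta_{k,k',r}\sum_{I,J\in[n]^r}(C^{\otimes r})_{IJ}\,W_A(Y_I)\,W_A(Y'_J).\tag{12}$$
The constants depend only on their subscripts. The $\alpha_{k,j}$ are real, and $|\beta_{k,k',0}|=1$. In particular $W_A(Y)$ is Hermitian, $W_0(Y)=\gamma(Y)$, and $W_A(b)=\gamma(b)-\langle A,b\rangle$.

**Lemma 4.3.** *Let $(\omega_z,A_z)$ be a random pair, consisting of a state and an antisymmetric matrix of operator norm at most 1. For even $k\geq 2$, define the antisymmetric tensor $\kappa$ of order $k$ by $\langle\kappa,Y\rangle=\mathbb E\,\omega_z(W_{A_z}(Y))$. Then*
$$\|\kappa\|_{\rm odd}=O(n^{(k-2)/4}).$$
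*If $k\ge4$ and $\mathbb E\,\omega_z(W_{A_z}(b)^2)=O(\|b\|^2)$ for all antisymmetric $b$, then*
$$\|\kappa\|_{\rm odd}=O(n^{(k-4)/4}).$$

*Proof.* Let $\nu_s$ be the least constant such that $\mathbb E\,\omega_z(W_{A_z}(Y)^2)\le\nu_s\|Y\|^2$ for all antisymmetric $Y$ of order $s$. Then $\nu_0=\nu_1=1$.

Take $Y,Y'$ of orders $s,s'$. Since $\|C\|_{\rm op}\le2$, Cauchy–Schwarz bounds the expectation of the $r$-th term of (12) by
$$O\big(\sqrt{\nu_{s-r}\,\nu_{s'-r}}\big)\,\|Y\|\,\|Y'\|.\tag{13}$$

If $s$ is odd, then $\mathrm{Alt}(Y\otimes Y)=0$. So (12) expresses $W_A(Y)^2$ through the terms with $r\ge1$. This gives $\nu_s=O(\max_{j<s}\nu_j)$.

If $s\ge2$ is even, apply (12) to each summand of $Y=\sum_je_j\otimes Y_j$. This writes $W_A(Y)$ as a bounded combination of
$$\sum_j\gamma_jW_A(Y_j)\qquad\text{and}\qquad\sum_{j,l}A_{jl}W_A(Y_{jl}).$$
Since $\|A\|^2\le n$, Cauchy–Schwarz gives $\nu_s=O(n)(\nu_{s-1}+\nu_{s-2})$.

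By induction, $\nu_s=O(n^{\lfloor s/2\rfloor})$. If $\nu_2=O(1)$, the same induction gives $\nu_s=O(n^{\lfloor s/2\rfloor-1})$ for $s\ge2$.

Finally, let $s,s'$ be odd with $s+s'=k$. To bound the corresponding flattening of $\kappa$, it suffices to test against $Y\otimes Y'$ with $Y,Y'$ antisymmetric. By (12) and (13), its norm is $O(n^{(s-1+s'-1)/4})$. Under the extra hypothesis, at least one of $s,s'$ is at least 3, and we save a factor $\sqrt n$. ∎

**Lemma 4.4.** $\|H\|_{\rm op}\le O(n^{d/2-1})\,(V_1+V_2)$.

*Proof.* Choose a state $\omega$ with $|\omega(H)|=\|H\|_{\rm op}$, and apply Lemma 4.2. Let $\Gamma_k(z)$ be the moment tensors of $\omega_z$, with $\Gamma_0=1$. Put $A_z=\Gamma_2(z)$. By (11),
$$2^{-d}\omega(H)=\mathbb E\,\omega_z(W_{A_z}(T))-\mathbb E\langle T,A_z\otimes y_z\rangle,$$
where
$$y_z=\sum_{j=1}^d\alpha_{q,j}\,\mathrm{Alt}\big(A_z^{\otimes(j-1)}\otimes\Gamma_{q-2j}(z)\big).$$

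Part 2 of Lemma 4.2 is the extra hypothesis of Lemma 4.3. So the first term has absolute value $O(n^{(q-4)/4})V_1$.

For the second term, apply the first bound of Lemma 4.3 to the single state $\omega_z$, with $A=0$. This gives $\|\Gamma_k(z)\|_{\rm odd}=O(n^{(k-2)/4})$ for even $k\ge2$.

Next, $\|A_z\otimes Y\|_{\rm odd}\le\sqrt n\,\|Y\|_{\rm odd}$ for every $Y$ of positive even order. Indeed, if a flattening keeps the two positions of $A_z$ together, use $\|A_z\|\le\sqrt n$. If it separates them, use $\|A_z\|_{\rm op}\le1$ and move one position of $Y$.

Together with $\|A_z\|_{\rm odd}\le1$, these bounds give $\|y_z\|_{\rm odd}=O(n^{(q-4)/4})$. So the second term has absolute value $O(n^{(q-4)/4})V_2$. ∎

### 4.3 Proof of Theorem 4.1

**The certificate.** The quantity $V_1$ is the value of an SDP, and $V_1\ge\|T\|$. Relax $V_2$ to the maximum $\bar V_2$ of $\mathbb E\langle T,A\otimes y\rangle$ over centered jointly Gaussian antisymmetric pairs $(A,y)$. The constraints are $\mathbb E[MM^{\mathsf T}]\preceq I$ for $M=A$ and for every odd flattening $M$ of $y$.

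This is an SDP in the covariance matrix of $(A,y)$. Multiplying a feasible point for $V_2$ by one standard Gaussian shows $\bar V_2\ge V_2$. Set
$$\mathrm{UB}=K_qn^{d/2-1}(V_1+\bar V_2),$$
where $K_q$ is the constant of Lemma 4.4. It remains to find a state with $|\omega(H)|=\Omega((V_1+\bar V_2)/\log^{d-1}n)$.

**Isolating one term.** We use polarization, as in the decoupling inequalities of [KN08, HKPT24]. Consider any state on three Majorana families $\sigma,\gamma,\eta$. A unit vector $a\in\mathbb R^3$ defines Majoranas $\chi=a_1\sigma+a_2\gamma+a_3\eta$. The energy $p(a)$ of the state restricted to $\chi$ is a form of degree $q$ in $a$.

Fix a finite set $\mathcal N$ of unit vectors on which no nonzero form of degree $q$ vanishes identically. It depends only on $q$. By equivalence of norms, every coefficient of $p$ is $O(\max_{a\in\mathcal N}|p(a)|)$. We output the restricted states for all $a\in\mathcal N$, so it suffices to make one coefficient large.

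**Case 1: $\bar V_2<2V_1$.** Let $y$ attain $V_1$. Use $\omega_\theta$ on $(\sigma,\gamma)$ with $\theta=c(\log n)^{1-d}$, and the maximally mixed state on $\eta$. By (6), the coefficient of $a_1a_2^{q-1}$ is $\pm q\langle T,Z^{(1)}(\theta)\rangle$. By Lemma 3.3, its absolute value is $\Omega(\theta V_1)$ when $c$ is small enough.

**Case 2: $\bar V_2\ge2V_1$.** For an antisymmetric matrix $A$, let
$$v(A)=\max_{\|y\|_{\rm odd}\le1}\langle T,A\otimes y\rangle,$$
which is the value of an SDP. By Lemma 2.2, polynomially many samples yield, with high probability and after rescaling, a matrix $A$ with $\|A\|_{\rm op}\le1$ and $v(A)=\Omega(\bar V_2/\log n)$.

Let the antisymmetric tensor $y$, of order $q-2$, attain $v(A)$. Use $\omega_\theta$ on $(\sigma,\gamma)$ with $\theta=c(\log n)^{2-d}$. On $\eta$, use the Gaussian state with second moment tensor $A$. By (6), the coefficient of $a_1a_2^{q-3}a_3^2$ is
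$$\pm\binom q2(q-2)\,\langle T,A\otimes Z^{(1)}(\theta)\rangle.$$
Every tensor $E$ satisfies $|\langle T,A\otimes E\rangle|\le v(A)\|E\|_{\rm odd}$. So by Lemma 3.3, this coefficient has absolute value $\Omega(\theta\,v(A))=\Omega(\bar V_2/\log^{d-1}n)$ when $c$ is small enough. ∎
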